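# Many halving lines: new lower bounds for levels, pseudolines and kinetic spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-point sets in the plane with $n^{1+1/(\log\log n)^6}$ halving lines. The best previous lower bound was $ne^{\Omega(\sqrt{\log n})}$. For pseudolines we obtain $n^{1+c}$ with an absolute constant $c>0$, which disproves the pseudoline version of the Erdős–Lovász–Simmons–Straus conjecture. We also improve the lower bounds for parametric minimum spanning trees and bottleneck paths, and show that the Euclidean minimum spanning tree of $n$ linearly moving points can change $n^{2+1/(\log\log n)^6}$ times.

## 1. Introduction

Van Goethem, van Kreveld, Löffler, Speckmann and Staals [7] analyse groups of moving entities through two objects. On the line they use the arrangement of trajectories. In higher dimensions they use the Euclidean minimum spanning tree (EMST), which determines the least distance threshold $f_G(t)$ at which a set $G$ of entities is connected at time $t$.

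Each object comes with an old open question. How often can the median of $n$ linearly varying values pass from one value to another? How often can the EMST of $n$ linearly moving points change? The first question is the dual form of the halving line problem. We improve the lower bounds for both.

Logarithms are to base 2, and
$$\delta(n)=(\log\log n)^{-6}.$$

**Halving lines.** For even $n$, take $n$ points in the plane with no three collinear. A *halving line* passes through two of them and splits the others equally. Let $h(n)$ be the maximum number of halving lines.

Erdős, Lovász, Simmons and Straus [6] proved $h(n)=\Omega(n\log n)$ and conjectured $h(n)=n^{1+o(1)}$. Tóth [13] proved $h(n)\ge ne^{\Omega(\sqrt{\log n})}$, and Nivasch [10] improved the constant in the exponent. Dey's upper bound $O(n^{4/3})$ [2] was recently improved to $O(n^{4/3-\epsilon})$ for some $\epsilon>0$ [11].

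**Theorem 1.** *For all large even $n$, $h(n)\ge n^{1+\delta(n)}$.*

Thus $\sqrt{\log n}$ in Tóth's exponent becomes $(\log n)^{1-o(1)}$. A bound $\Omega(nf(n))$ for halving lines gives $\Omega(nf(k))$ for $k$-sets [3], so there can be $\Omega(nk^{\delta(k)})$ $k$-sets for large $k\le n/2$. Theorem 1 does not refute the conjecture of [6], which remains open for straight lines.

**Pseudolines.** A simple pseudoline arrangement is encoded by an *allowable sequence*: a sequence of adjacent swaps on $n$ wires in which every pair is swapped exactly once. A swap of places $p$ and $p+1$ has *position* $p$, and is *halving* if $p=n/2$. The known bounds on the maximum number of halving swaps are $n2^{\Omega(\sqrt{\log n})}$, due to Klawe, Paterson and Pippenger [9], and $O(n^{4/3})$ [12].

**Theorem 2.** *There is a constant $c>0$ such that, for all large even $n$, some allowable sequence on $n$ wires has at least $n^{1+c}$ halving swaps.*

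Any proof of the conjecture must therefore use the straightness of the lines.

**Spanning trees.** Let a graph with $n$ edges have weights linear in $t$. Eppstein showed that its minimum spanning tree can change $\Omega(n\log n)$ times [5]. The *bottleneck function* of two terminals is the minimum, over paths joining them, of the largest weight on the path. It can have $\Omega(n\alpha(n))$ breakpoints [4], and Eppstein [5] asked for a stronger bound. For the EMST of linearly moving points, the best lower bound we know of is $\Omega(n^2)$ [8], and the best upper bound is $O(n^{2.63})$ [1].

**Theorem 3.** *For all large $n$:*

*(a) Some series-parallel network with at most $n$ edges and linear weights has at least $n^{1+\delta(n)}$ bottleneck breakpoints, and at least as many changes of its minimum spanning tree.*

*(b) Some set of $n$ points moving with constant velocities in the plane has at least $n^{2+\delta(n)}$ EMST changes. For one pair $G$ of these points, $f_G$ has at least that many breakpoints.*

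**Method.** Call the ratio of halving vertices to lines the *gain*. In dual form, Tóth and Nivasch replace each line by a bundle of parallel lines and add a line at each halving vertex. This doubles the gain. The bundles must be as large as the current gain, so $L$ doublings cost $2^{\Theta(L^2)}$ lines.

We keep their bundles, but at each vertex we insert a grid of copies of a whole second arrangement with integer slopes. As in the classical grid examples for point–line incidences, each new line serves many copies. One step then multiplies the two gains, up to a constant. Most of the work lies in keeping the slopes integral and small enough to iterate.

## 2. Designs

Lines are graphs $\ell(t)=st+\beta$ in the $(t,y)$-plane, and families of lines are multisets. Translates are vertical translates. The *balance* of a point is the number of lines strictly below it minus the number strictly above it. A *halving vertex* is a point of balance 0 that lies on exactly two lines, of different slopes. Halving vertices survive small perturbations, and in general position they are dual to halving lines.

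A *design* with $n$ lines and integer *gain* $g\ge1$ is a family of $n$ red and blue lines with $gn$ marked halving vertices. Each mark $v$ must lie on a red line $A_v$ and a blue line $B_v$. Their slopes are denoted $a_v$ and $b_v$.

Put $\gamma=\sqrt2-1$. The *axis* of $v$ is the line $(1-\gamma)A_v+\gamma B_v$, and $c_v$ is its slope. Let
$$\Box_v(r)=\{(t,y): |y-A_v(t)|\le r,\ |y-B_v(t)|\le r\}.$$

Let $D,X$ be positive integers, $\sigma\ge1$, and $0<w,\theta\le1$. The *box* of $v$ is $\Box_v=\Box_v(w)$. A line is *axial* for $v$ if it meets $\Box_v$ and its slope is within $\theta\sigma$ of $c_v$. The design has *parameters* $(D,\sigma,w,\theta,X)$ if the following hold.

- **(P1)** All slopes are integers in $[-D,D]$ and all intercepts lie in $[-2,2]$. All boxes lie in $[-1/D,1/D]\times[-1,1]$.
- **(P2)** Every mark has $\sigma\le|b_v-a_v|\le2\sigma$.
- **(P3)** No line of the design other than $A_v,B_v$ meets $\Box_v$. The boxes have disjoint projections to the $t$-axis.
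- **(P4)** No axial line of $v$ meets another box. For each $v$, the sequence $\chi(v,u)$, with $u$ running over the marks from left to right, has total variation at most $X$.

Here $\chi(v,v)=0$, and otherwise $\chi(v,u)=\pm1$ according as $\Box_u$ is above or below the axial lines of $v$. This is well defined because those lines form a connected family. Discarding marks preserves (P1)–(P4).

Given a scale $\mu>0$, we use the following coordinates at a mark $v$:
$$P=\frac{y-A_v(t)}{\gamma\mu},\qquad R=\frac{y-B_v(t)}{(1-\gamma)\mu}.\tag{1}$$
The axis is $P+R=0$. The translate of a line *with offset $p$* is its translate by $\gamma\mu p$ if it is red, and by $(1-\gamma)\mu p$ if it is blue. At every mark on the original line, this translate has equation $P=p$ or $R=p$ respectively.

**Lemma 4.** *For distinct marks $u,v$, every segment from $\Box_u(0.7w)$ to $\Box_v(0.7w)$ has slope at most $10D$ in absolute value.*

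*Proof.* The marks lie on the graph of the $(n/2)$-th smallest of the values $\ell(t)$, which is $D$-Lipschitz. The projection of $\Box_v$ has half-length $r_v=2w/|b_v-a_v|\ge w/D$. Points of $\Box_v$ differ in height from $v$ by at most $w+Dr_v\le2Dr_v$.

Let $\Delta>r_u+r_v$ be the horizontal distance between $u$ and $v$. The segment has width at least $0.3\Delta$ and height at most $3D\Delta$. ∎

Consequently the functions $y\pm11Dt$ map the shrunken boxes $\Box_v(0.7w)$ to disjoint intervals, in monotone order. Between any two consecutive marks there are therefore lines of both slopes $\pm11D$ that separate all earlier shrunken boxes from all later ones. We call them *separators*. Their intercepts are at most 12 in absolute value.

**Rebalancing.** Suppose some points, each on exactly two lines, form clusters with such separators between them. Suppose also that the balance is constant on each cluster and has total variation $V$ from left to right. All these balances have the same parity. Adding a separator changes one consecutive difference by $\pm2$, with the sign of our choice, and leaves the others unchanged. So $V/2$ separators make the balance constant. Horizontal lines above or below all the clusters then make it zero.

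Our starting design comes from the doubling step of Tóth and Nivasch.

**Lemma 5.** *For every $g$ there is a design of gain $g$ with some parameters.*

*Proof.* Start with a red and a blue line and mark their crossing. Suppose we have $n$ lines and $N$ marks. Perturb the intercepts so that the marks have distinct abscissae and no axis contains another mark. This is possible because, for $u\ne v$, one of $A_v,B_v$ misses $u$, and translating it destroys either coincidence.

Choose $Q$ large and then $\mu$ tiny. Replace each red line by its translates with offsets $1,\dots,Q$, and each blue line by those with offsets $-1,\dots,-Q$. At each old mark $v$, add the line $P+R=1/2$. Mark its $2Q$ crossings with the lines $P=j$ and $R=-j$.

At such a crossing, the translates of $A_v$ and $B_v$ contribute 1 to the balance, and all other translates together contribute 0. The added lines contribute an amount that depends only on $v$ and has absolute value less than $N$. Rebalancing, with very steep lines as separators, takes $O(N^2)$ lines. Colour all translates red and all other lines blue.

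We now have $Qn+O(N^2)$ lines and $2QN$ marks, so for large $Q$ the ratio of marks to lines grows by a factor of at least $3/2$. Each slope difference at a mark is multiplied by $\gamma$ or $1-\gamma$. After $m$ rounds there are thus at most $m+1$ values of $|b_v-a_v|$. For large $m$, one value is shared by at least $g$ times as many marks as there are lines. Keep exactly that many.

Finally, perturb to rational slopes and generic intercepts, and rescale to make the slopes integers and the picture small. Then (P1)–(P4) hold with suitable $D,\sigma$, small $w,\theta$, and large $X$. ∎

## 3. The product of two designs

**Lemma 6.** *Let $Z$ have $n$ lines, gain $g$ and parameters $(D,\sigma,w,\theta,X)$. Let $Z'$ have the corresponding primed data, and suppose $64$ divides $gg'$. Put*
$$Q=gX,\qquad \theta^*=10^{-3}\min\{\theta',(Q\sigma')^{-2}\},\qquad M=\left\lceil \frac{10^3D'}{\theta\theta^*}\right\rceil .$$
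*There is a design $Z*Z'$ with $n^*=16QMnn'$ lines, gain $gg'/64$ and parameters $(D^*,\sigma^*,w^*,\theta^*,X^*)$, where $X^*=X'+13Q$ and*
$$\frac1{w^*}=O\!\left(\frac{QM^2}{ww'}\right),\qquad \frac{D^*}{\sigma^*}=O\!\left(\frac{MD}{\sigma\sigma'}\right),\qquad \sigma^*\le\max\left\{\sigma,\ O\!\left(\frac{\sigma'QM}{w'}\right)\right\}.$$
*The implied constants are absolute.*

*Proof.* Put
$$\mu=\frac{w}{30Q},\quad \rho=\frac1{10M},\quad \eta=\frac{\rho}{100},\quad \varepsilon=\frac{\eta w'}{10Q},\quad K=\left\lceil\frac5{\rho\varepsilon\sigma}\right\rceil .$$
We will use the inequalities $\sigma'\le2D'$, $M\ge10^6Q^2\sigma'^2D'$ and $\rho D'\le10^{-4}\theta\theta^*$.

**Step 1: frames and cells.** At each mark $v$ of $Z$, define coordinates $(T,Y)$ by
$$P=T-\rho Y,\qquad R=-T+2\rho Y.$$
Call a line *flat* at $v$ if it has equation $Y=sT+e$ with $|s|\le2D'$, and call $s$ its *frame slope*. The equation can be written $(1-2\rho s)P+(1-\rho s)R=\rho e$. Substituting (1) shows that the line is the graph of a function $\ell$ with
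$$y-\ell(t)=\kappa\,(Y-sT-e)\quad\text{for some }\kappa\ge\rho\mu/5,\tag{2}$$
$$\operatorname{slope}(\ell)=a_v+(b_v-a_v)\psi(\rho s),\qquad \psi(x)=\frac{\gamma(1-x)}{1-(2-\gamma)x}.\tag{3}$$
We have $\psi(0)=\gamma$. For $|x|\le1/100$, the first derivative of $\psi$ lies in $[1/5,1/3]$ and the second lies in $[0,1]$.

By (2), being above a flat line means the same in both coordinate systems. By (3), a flat line has slope between $a_v$ and $b_v$, and it is axial for $v$ if it meets $\Box_v$.

For $1\le j\le Q$ and $1\le k\le M$, the *cell* $(v,j,k)$ is the set
$$|T-j|\le\eta/D',\qquad |Y-k|\le\eta .$$
The cells with given $v,j$ form a *column*. On the cell, $P$ and $R$ are within $2\eta$ of $j-\rho k$ and $-j+2\rho k$. Hence the cell lies in $\Box_v(w/10)$. Also,
$$B_v(t)-A_v(t)=\mu\,\bigl(T-(2-\gamma)\rho Y\bigr).\tag{4}$$
So the cells of $v$ have disjoint projections to the $t$-axis. They occur column by column, and monotonically in $k$ within each column.

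**Step 2: the lines.** Let $S$ be the sum of the slopes in $Z'$, so $|S|\le n'M$. Replace each line of $Z$ by a *bundle* of translates.

- For a red line, take offset $j-\rho(k+\frac12)$ with multiplicity $n'$, for every $j$ and $k$.
- For a blue line, take offset $-j-\frac12$ with multiplicity $n'M-S$, for every $j$.

Pad each bundle to exactly $2QMn'$ lines using offset $Q+1$. The bundles of $A_v$ and $B_v$ miss the cells of $v$. Every translation is by at most $w/10$, so every other bundle misses these cells too, on the same side as its original line.

For each $v$ and each integer $s\in[-D',D']$, choose $\tilde s$ within $\varepsilon$ of $s$ so that frame slope $\tilde s$ gives a true slope in $K^{-1}\mathbb Z$. This is possible because, by (3), the available true slopes fill an interval of length at least $2\sigma\rho\varepsilon/5>1/K$.

For each $v$ and each line $st+\beta$ of $Z'$, add the *helper lines*
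$$Y=\tilde sT+i+\eta\beta,\qquad i=1-M,\dots,2M,\tag{5}$$
with the colour of that line. There are $3Mn'$ helpers at $v$. They are flat and meet $\Box_v$ at $T=0$, so they are axial for $v$.

**Step 3: each cell contains a copy of $Z'$.** Over the $T$-range of cell $(v,j,k)$, the $Y$-coordinate of (5) is within $5\eta$ of the integer $sj+i$. The helper therefore passes below the cell if $i<k-sj$, and above it if $i>k-sj$. The index $i=k-sj$ is available because $M\ge QD'$. The $n'$ helpers with these indices form the *copy* in the cell.

Use cell coordinates $t'=(T-j)/\eta$ and $y'=(Y-k)/\eta$. The cell becomes the rectangle in (P1) for $Z'$. The copy of the line $st+\beta$ becomes
$$y'=\tilde st'+\beta+(\tilde s-s)j/\eta .$$
For $|t'|\le1$ this differs from the original by at most $\varepsilon+\varepsilon Q/\eta\le w'/5$.

Let $u$ be a mark of $Z'$. Consider the parallelogram of points within vertical distance $w'/2$, in cell coordinates, of the copies of both $A'_u$ and $B'_u$. It contains $u$, and its part in $|t'|\le1$ lies in $\Box'_u(0.7w')$. By convexity all of it lies there. Every other line of the copy misses $\Box'_u(0.7w')$, on the same side as its original.

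Call the crossing of the copies of $A'_u$ and $B'_u$ the *new vertex* $(v,j,k,u)$. Put $w^\circ=\rho\mu\eta w'/10$. By (2), the box of radius $w^\circ$ around the new vertex lies in the parallelogram above, and so meets no other line. The copy contributes 0 to the balance of the new vertex.

**Step 4: balance.** Consider the bundles of $A_v$ and $B_v$, together with the helpers of $v$ outside the copy. The number of these lines below cell $(v,j,k)$ is
$$n'(jM-k+1)+(n'M-S)(Q-j+1)+\bigl(n'(k+M-1)-jS\bigr).$$
The coefficients of $j$ and $k$ vanish. These lines therefore contribute the same amount to the balance of every new vertex.

The other bundles together contribute 0, since they have equal sizes and $v$ was halving. The helpers of the other marks $\bar v$ contribute $3Mn'\sum_{\bar v}\chi(\bar v,v)$. Thus the balance depends only on $v$, and by (P4) its total variation is at most
$$3Mn'\cdot gn\cdot X=3QMnn'.$$

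Rebalance using the separators of $Z$. Bundles, helpers and separators number at most $(2+3+1.5)QMnn'$. At most as many lines $y=\pm2$ make the balance zero. The number of lines is now even, and we pad it to $16QMnn'$ with pairs of lines $y=\pm2$. The added lines are coloured arbitrarily. All $gg'QMnn'$ new vertices are now halving.

**Step 5: (P2) and (P3).** By (3), the absolute slope difference at a new vertex lies between $0.19\rho\sigma\sigma'$ and $1.4\rho\sigma\sigma'$. So for some $\sigma^\circ\in\{0.19,0.38,0.76\}\cdot\rho\sigma\sigma'$, at least a third of these differences lie in $[\sigma^\circ,2\sigma^\circ]$. Mark $(gg'/64)n^*$ of the corresponding vertices. This is a quarter of all new vertices.

New boxes in different cells have disjoint $t$-projections by Step 1. Within one cell, (4) shows that $t$ is an affine function of $t'-(2-\gamma)\rho y'$. Apply Lemma 4 to $Z'$ and note that $20\rho D'<1$. It follows that the new boxes of a cell have disjoint $t$-projections, in the order of $Z'$ or its reverse.

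**Step 6: (P4).** Let $\ell$ be axial, with respect to $w^\circ,\sigma^\circ,\theta^*$, for the new mark $(v,j,k,u)$. By Taylor's theorem,
$$\bigl|(1-\gamma)\psi(\rho\tilde a'_u)+\gamma\psi(\rho\tilde b'_u)-\psi(\rho c'_u)\bigr|\le\rho\varepsilon+2\rho^2\sigma'^2\le0.2\,\theta^*\rho\sigma'.$$
Also $\sigma^\circ$ is at most the absolute slope difference at this mark, which is at most $|b_v-a_v|\rho\sigma'$. Hence $(\operatorname{slope}(\ell)-a_v)/(b_v-a_v)$ is within $1.2\theta^*\rho\sigma'$ of $\psi(\rho c'_u)$. By (3), $\ell$ is flat, and its frame slope $s$ satisfies
$$|s-c'_u|\le6\theta^*\sigma'.\tag{6}$$

So $\ell$ is axial for $v$ in $Z$, and in cell coordinates it is axial for $u$ in $Z'$. It therefore misses the new boxes outside $\Box_v$, with signs given by $\chi(v,\cdot)$. It also misses the other new boxes in its own cell, with signs given by $\chi'(u,\cdot)$.

Suppose $\ell$ meets a different cell $(v,\bar j,\bar k)$. It passes within $3\eta$ of both cell centres in the $Y$-direction, so
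$$|s(\bar j-j)-(\bar k-k)|\le6\eta .$$
This forces $\bar j\ne j$. Put $m=(b'_u-a'_u)(\bar j-j)$, a nonzero integer with $|m|\le2Q\sigma'$. Since $c'_u(\bar j-j)\equiv m\sqrt2 \pmod 1$, inequality (6) gives
$$\operatorname{dist}(m\sqrt2,\mathbb Z)\le6\eta+6\theta^*\sigma'Q<\frac1{8Q\sigma'}.$$
But $\operatorname{dist}(m\sqrt2,\mathbb Z)\ge1/(4|m|)$, because $|2m^2-p^2|\ge1$ for every integer $p$. This contradiction shows that $\ell$ misses every other cell.

Within a column, the side of $\ell$ on which a cell lies is monotone in $k$. The whole sign sequence thus has total variation at most $X+X'+4Q+8\le X'+13Q$.

**Step 7: (P1).** All slopes are multiples of $1/K$ of absolute value at most $11D$. All intercepts have absolute value at most 12. Apply the map $(t,y)\mapsto(t/(11K),\,y/11)$. Then (P1)–(P4) hold with
$$D^*=11KD,\qquad \sigma^*=K\sigma^\circ,\qquad w^*=w^\circ/11 .$$
The stated bounds on $w^*$ and $D^*/\sigma^*$ follow by substitution. Finally,
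$$1\le0.95\,\sigma'/\varepsilon\le\sigma^*\le\rho\sigma'\sigma+5\sigma'/\varepsilon\le\max\{\sigma,10\sigma'/\varepsilon\},$$
and $1/\varepsilon=10^4QM/w'$. ∎

## 4. Iteration and proof of Theorem 1

**Proposition 7.** *For all large $n$ there is a design with at most $n$ lines and gain at least $n^{3\delta(n)}$.*

*Proof.* Fix a design $Z_0$ of gain 128. Let $d\ge1$ and $r=C_0d^2$, where $C_0$ is a large integer constant. For $0\le i<d$, *stage $i$* constructs
$$Z_{i,1}=Z_i,\qquad Z_{i,j+1}=Z_{i,j}*Z_i\quad(1\le j<r),\qquad Z_{i+1}=Z_{i,r}.$$
The gain of $Z_{i,j}$ is $64\cdot2^{jr^i}$. Implied constants in the following induction depend only on $Z_0$.

In each product $X'\le X\le X^*\le14gX$. A product in stage $i$ therefore increases $\log X$ by $O(r^{i+1})$. Hence $\log X$ and $\log Q$ are $O(r^{i+2})$ throughout stage $i$.

We prove by induction that
$$\log\sigma(Z_i)\le r^{i+2}.\tag{7}$$
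This holds for $i=0$ if $C_0$ is large. Assume it for all indices up to $i$. The estimates below then apply in every stage up to $i$.

First, every product in stage $i$ satisfies
$$\log(1/\theta^*)\le10+\max\{\log(1/\theta(Z_i)),\,O(r^{i+2})\}.$$
Iterating over the stages gives $\log(1/\theta)=O(r^{i+2})$ for all designs of stage $i$. Thus $\log(M/D')=O(r^{i+2})$ in that stage.

Next let $s_i=\log(D/\sigma)$ for $Z_i$. Lemma 6 gives $s_{i+1}\le rs_i+O(r^{i+3})$, whence $s_i=O(dr^{i+2})$. Together with (7), this gives $\log M=O(dr^{i+2})$ in stage $i$.

Now let $p_i$ and $p_{i,j}$ be the values of $\log(1/w)$ for $Z_i$ and $Z_{i,j}$. Lemma 6 gives $p_{i,j}\le j\,(p_i+O(dr^{i+2}))$. Therefore
$$p_{i,j}=O(jd^2r^{i+2}).\tag{8}$$

The last bound of Lemma 6 now yields $\log\sigma(Z_{i+1})=O(d^2r^{i+2})$. This is at most $r^{i+3}$ when $C_0$ is large, which completes the induction. Fix such a $C_0$.

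The logarithm of the number of lines obeys the same recurrence as $p_{i,j}$, so it also satisfies (8). Thus for each $L=jr^i$ we have a design with gain at least $2^L$ and at most $2^{Cd^6L}$ lines, where $C\ge1$ is absolute. Every real $x\in[1,r^d]$ has such an $L$ in $[x/2,x]$.

Given large $n$, take $d=\lceil\log\log n/\log\log\log n\rceil$, so that $r^d\ge d^{2d}\ge\log n$. Take $x=\log n/(Cd^6)$. The resulting design has at most $n$ lines and gain at least $n^{1/(2Cd^6)}\ge n^{3\delta(n)}$. ∎

*Proof of Theorem 1.* Take this design, with $n_0\le n$ lines and gain $g$, and put $k=\lfloor n/n_0\rfloor$. Replace each line $\ell$ by $\ell+\xi,\dots,\ell+k\xi$ for tiny $\xi>0$. Near each mark $v$, the $k$ crossings of $A_v+j\xi$ with $B_v+(k+1-j)\xi$ are halving.

Pad to $n$ lines with equally many lines far above and far below; this is possible because $n_0$ is even. Perturb to general position and dualize. We obtain at least $kgn_0\ge gn/2\ge n^{1+\delta(n)}$ halving lines. ∎

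## 5. Pseudolines: proof of Theorem 2

With pseudolines, crossings can be postponed. This lets a single grid serve at every level of the recursion, at constant cost per level.

Fix a *base sequence*: an allowable sequence on an even number $K$ of wires with at least $6K$ halving swaps. One is obtained by perturbing and sweeping a design from Lemma 5.

A *wire* is now a pair of integers $(\alpha,\beta)$, with slope $\alpha$ and height $y(t)=\alpha t+\beta$. For integer $t$, let $\pi_t$ order a finite set of wires from bottom to top by height, putting the larger slope lower in a tie. Wires of equal slope keep their relative order throughout the construction.

In any order, two wires of different slopes are *crossed* if the one of larger slope is higher. An adjacent swap is *legal* if it makes its pair crossed. A sequence of legal swaps never swaps a pair twice. We use two observations.

**Sorting.** If every pair crossed in $\pi$ is crossed in $\pi'$, then legal swaps lead from $\pi$ to $\pi'$. Indeed, repeatedly swap an adjacent pair on which the current order and $\pi'$ disagree.

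**Sliding.** Let $U$ and $V$ be blocks of $W$ wires each. Suppose $U$ is directly below $V$ and every slope in $U$ exceeds every slope in $V$. Take a legal sequence inside $V$ whose marked swaps have nondecreasing positions. We can run it while exchanging the two blocks, so that every marked swap has position $W$ in $U\cup V$.

To do so, before a marked swap of position $p$ in $V$, move wires of $U$ up across all of $V$, topmost first, until $W-p$ remain below. At the end move the rest. The internal order of $U$ is unchanged.

Now put
$$u_m=2(2K)^{m-1},\qquad \tau_m=(4K)^m,\qquad H_m=K(8K^2)^m,$$
$$\Lambda_0=\{0,1\},\qquad \Lambda_m=\Lambda_{m-1}+u_m\{0,\dots,K-1\}.$$
Then $\Lambda_{m-1}\subseteq[0,u_m/2]$, $|\Lambda_m|=2K^m$, and
$$K\tau_{m-1}u_m/2=H_{m-1},\qquad \tau_mu_m=8H_{m-1}.\tag{9}$$
An *$m$-strip at time $t$* consists of all wires with slope in $\Lambda_m$ whose height at time $t$ lies in a given set of $H_m$ consecutive integers.

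**Lemma 8.** *Suppose a finite set of wires with slopes in $\Lambda_m$ contains an $m$-strip at an integer time $t$. Then some legal sequence from $\pi_t$ to $\pi_{t+\tau_m}$ has at least $(16K^3)^m$ marked swaps with nondecreasing positions.*

*Proof.* For $m=0$, two wires of the strip have equal heights at time $t$. Sort from $\pi_t$ to $\pi_{t+1}$ and mark their swap.

Let $m\ge1$ and write $H=H_{m-1}$. We may assume that the strip has heights in $[0,H_m)$. A wire has *class* $a$ if its slope lies in $au_m+\Lambda_{m-1}$. The *bundle* $(a,b)$ consists of the given wires of class $a$ with $\lfloor y(t)/(2H)\rfloor=b$. The *group* $q$ consists of the bundles with $a+b=q$.

*Phase 1.* Sort from bottom to top by increasing group, then by decreasing class, then by $\pi_t$. This preserves the order within each class. If wires of classes $a<a'$ are crossed in $\pi_t$, then $b'\ge b$, so $q'>q$ and they remain crossed. The sorting can therefore be done legally.

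*Phase 2.* Each group with $K-1\le q<4K^2$ has $K$ bundles of exactly $2H|\Lambda_{m-1}|$ wires. There are at least $3K^2$ such groups. Process them from bottom to top.

In each group, run the base sequence on the $K$ bundles, exchanging them as blocks. This is legal because the bundles start in decreasing class order. At each halving exchange, apply the induction hypothesis inside the upper bundle and use sliding.

We check that the hypothesis applies. If this bundle $(a,b)$ has been used $i<K$ times before, its internal order is $\pi_{t'}$ with $t'=t+i\tau_{m-1}$. Subtract the common motion $au_m(t'-t)$, which does not affect the order. By (9), each of its wires has then risen by between $0$ and $H$ since time $t$. So the bundle contains all wires with reduced slope in $\Lambda_{m-1}$ and reduced height in $[2Hb+H,\,2Hb+2H)$ at time $t'$. These form an $(m-1)$-strip.

All marks in a group occur at its middle position, so the marked positions are nondecreasing. Their number is at least
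$$3K^2\cdot6K\cdot(16K^3)^{m-1}\ge(16K^3)^m.$$

*Phase 3.* Sort to $\pi_{t+\tau_m}$. We must check that every crossed pair is crossed in that order. Two wires of one class are currently ordered as in $\pi_{t'}$ for some $t'\le t+K\tau_{m-1}\le t+\tau_m$, so this holds for them.

Suppose wires of classes $a<a'$ are crossed. Then $q'\ge q$, so
$$y(t)-y'(t)<2H(b-b'+1)\le4H(a'-a).$$
Their slopes differ by at least $(a'-a)u_m/2$. By (9), the steeper wire gains at least $4H(a'-a)$ in time $\tau_m$. The pair is therefore crossed in $\pi_{t+\tau_m}$. ∎

*Proof of Theorem 2.* An $m$-strip has $W=2K(8K^3)^m$ wires. Choose the largest $m$ with $2W\le n$. Put $W$ additional wires of larger slope below the strip, and apply Lemma 8 and sliding. Add $(n-2W)/2$ idle wires at each end.

We obtain at least $(16K^3)^m$ halving swaps, and no pair is swapped twice. Complete the sequence by sorting to the reverse of the initial order. Since $K$ is constant,
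$$(16K^3)^m=\Omega\bigl(n^{1+1/\log(8K^3)}\bigr).$$
So any positive $c<1/\log(8K^3)$ works. ∎

## 6. Spanning trees: proof of Theorem 3

### Formulas

A *formula* is a tree of AND and OR gates, of arbitrary fan-in, whose leaves are predicates "the point is above $\ell$". The leaf lines need not belong to the design, but must obey the slope and intercept conditions of (P1).

A design with $n$ lines *carries formulas* if there are formulas $\Phi_A,\Phi_B$, with at most $n$ leaves in total, such that for every mark $v$:

- on $\Box_v$, the formula $\Phi_A$ is equivalent to "above $A_v$", and none of its leaf lines other than $A_v$ meets $\Box_v$;
- the same holds for $\Phi_B$ and $B_v$.

**Lemma 9.** *The designs of Proposition 7 can be chosen to carry formulas of depth $O(\log n)$.*

*Proof.* Translating all leaves of $\Phi_A$ by $\gamma\mu p$ gives one formula that expresses $P>p$ near every mark simultaneously, for the offsets $p$ used below. Similarly, $\Phi_B$ gives $R>p$. An AND of at most two separator predicates gives a formula $E_v$ that is true on the shrunken box of $v$ and false on all the others.

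In Lemma 5, begin with two one-leaf formulas. In each doubling step take the new formulas
$$\bigvee_{j=1}^Q\bigl([P>j]\wedge[R>-j]\bigr)\qquad\text{and}\qquad\bigvee_v\bigl(E_v\wedge[\text{above the line added at }v]\bigr).$$
They have the required properties near each new mark, and at most $Qn+3N$ leaves. Padding with $O(N)$ pairs of distant lines preserves the bound on leaves. In all perturbations, move a leaf line equal to some $A_v$ or $B_v$ together with that line. Include the leaf lines in the final rounding and choice of parameters. Thus $Z_0$ carries formulas.

Now suppose that $Z$ and $Z'$ in Lemma 6 carry formulas. The formula
$$E_{j,k}=[P>j-\rho(k+\tfrac12)]\wedge[R>-j+\rho(2k-1)]$$
has at most $n$ leaves. It is true on cell $(v,j,k)$ for every $v$, and false on all other cells.

For a leaf line $\ell=st+\beta$ of the formulas of $Z'$, define lines $\ell_{v,i}$ by (5). Replace the leaf by
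$$\bigvee_i\Bigl(\ \bigvee_v\bigl(E_v\wedge[\text{above }\ell_{v,i}]\bigr)\ \wedge\bigvee_{j:\,1\le i+sj\le M}E_{j,\,i+sj}\Bigr),$$
omitting terms with an empty disjunction. On cell $(v,j,k)$ only the term $i=k-sj$ can be true. So there this formula says "above the copy of $\ell$".

By Step 3, the substituted formulas have the required values on the new boxes. By the arguments of Steps 2 and 3, no unwanted leaf line meets a new box. The rescaling in Step 7 gives (P1) for all leaf lines.

Each replacement has at most $9Mgn+QMn\le10QMn$ leaves, so the total is at most $n^*$. The new depth is at most the sum of the old depths plus 4. Since $n^*\ge16nn'$, the depth stays logarithmic. ∎

### Proof of (a)

Take the design of Proposition 7, with $n_0\le n$ lines and gain $g$, and put $k=\lfloor n/n_0\rfloor$. Replace OR by min and AND by max in its formulas. This gives functions $F_A,F_B$ that equal $A_v,B_v$ near the abscissa of each mark $v$. For tiny $\xi>0$, the function
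$$F=\max_{1\le j\le k}\min(F_A+j\xi,\ F_B-j\xi)$$
has $k$ concave breakpoints near each mark. That is at least $gn/2$ in total, all in $[-1,1]$.

As in [5], read max as series composition and min as parallel composition. Then $F$ is the bottleneck function of a series-parallel network with at most $n$ edges, one for each leaf.

Perturb the edge weights to general position. Near each former concave breakpoint, $F$ remains nonconvex, so it still has a concave breakpoint. There $F$ is locally the minimum of the weights of two edges $e,e'$. The lighter edges do not connect the terminals, but do so together with either $e$ or $e'$. Thus $e$ and $e'$ join the same two components of the lighter edges, and the minimum spanning tree exchanges them. ∎

### Proof of (b)

We draw this network with axis-parallel conductors for its vertices and gaps for its edges. Remove gates with one input, and number the leaves from left to right. Draw leaf $i$ as two vertical segments, from $(10i,1)$ to $(10i,2)$ and from $(10i,-\frac12)$ to $(10i,-2)$.

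Inductively, a subformula of depth $e$ is drawn in $|y|\le2e+2$, with one terminal on the top side and one on the bottom side. At a gate of depth $e$, first extend the children's terminals vertically to $y=\pm(2e+2)$.

- For parallel composition, join all upper ends horizontally, and likewise all lower ends.
- For series composition, join each child's lower end to the next child's upper end. The conductor runs along the bottom side, up midway between the two children, and along the top side.

Distinct conductors are at least $3/2$ apart. The depth is $O(\log n)$, so their total length is $O(n\log n)$. Put a stationary point at every point of $(\frac12\mathbb Z)^2$ on a conductor.

Let edge $i$ have weight $s_it+\beta_i$. For tiny $\lambda>0$, move the point $(10i,1)$ to
$$p_i=\Bigl(10i-\tfrac12\lambda s_i,\ \sqrt{1+\lambda^2\beta_i-\tfrac14\lambda^2s_i^2}\Bigr).$$
Add moving points $(10i+t,0)$ for $-n\le i\le n$.

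Consider a time $t=10j+\lambda\tau$, with $j\in\{0,\dots,n-1\}$ and $|\tau|\le1$. Every gap $i$ contains a moving point. It is at distance about $1/2$ from the lower conductor, and its squared distance from $p_i$ is
$$1+\lambda^2(\tau^2+s_i\tau+\beta_i).$$

Kruskal's algorithm first uses edges shorter than $3/4$. These connect the points of each conductor, and attach the moving point of each gap to its lower conductor. The only edges shorter than $5/4$ between the resulting components join the $p_i$ to the moving points in their gaps. They are ordered exactly as the network weights at parameter $\tau$.

Hence the EMST changes at least $gn/2$ times for each $j$. If $G$ consists of one stationary point from each terminal conductor, then
$$f_G(t)^2=1+\lambda^2\bigl(\tau^2+F(\tau)\bigr),$$
so $f_G$ also has at least $gn/2$ breakpoints for each $j$.

We have used $O(n\log n)$ points and obtained at least $n^{2+3\delta(n)}/2$ changes. Given a target number $N$ of points, take $n=\Theta(N/\log N)$ and pad with distant stationary points. Since $N^{\delta(N)}$ eventually exceeds every fixed power of $\log N$, the count is at least $N^{2+\delta(N)}$. ∎
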